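\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=3.2cm,right=3.2cm,top=4cm,bottom=4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mT}{\mathbb T}
\newcommand{\mR}{\mathbb R}
\newcommand{\mS}{\mathbb S}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\allowdisplaybreaks

\begin{document}
\title[Kolmogorov $4/5$ law with smooth forcing]{Kolmogorov $4/5$ law for the 3D Navier--Stokes equations with smooth forcing}
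\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kolmogorov $4/5$ law holds, with a positive dissipation rate, for a family of uniformly bounded steady solutions to the 3D Navier--Stokes equations whose forces converge in $C^\infty$ as the viscosity $\nu$ vanishes. These states can be reached from rest, and the law is valid on the range $\sqrt\nu\ll\ell\ll1$, whose lower end is of optimal order. For general Leray--Hopf solutions on a finite time interval, we remove the regularity hypothesis from the $L^p$-in-time law of Hofmanov\'a, Pappalettera, Zhu and Zhu. For precompact data and forces we show that this law is equivalent to strong $L^2$ compactness, and we characterize its dissipative scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two predictions are central to Kolmogorov's theory of turbulence \cite{Kol41,Fr95}. A fluid stirred at large scales dissipates energy at a rate $\eps$ which stays positive as the viscosity vanishes, and this rate determines the third moment of the velocity increments. We study both predictions for the Navier--Stokes system on $\mT^3=(\mR/2\pi\mathbb Z)^3$,
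\begin{equation}\label{eq:v}
\p_tv_\nu+v_\nu\cdot\nabla v_\nu+\nabla p_\nu=\nu\Delta v_\nu+f_\nu,\qquad\dv v_\nu=0,
\end{equation}
with velocity $v_\nu$, pressure $p_\nu$, force $f_\nu$ and viscosity $\nu\in(0,1)$. The measure on $\mT^3$ is normalized to have mass one.

The first prediction is known as anomalous dissipation, or the zeroth law. Examples on a finite time interval were found by Bru\`e and De Lellis \cite{BDL23} and refined in \cite{BCCDLS,Ch23,CP25,Li26}, and in \cite{JS24} with time-independent forces. For long-time averages, Cheskidov \cite[Theorem 1.3]{Ch23} constructed time-periodic solutions with forces converging in $C(\mR;L^2)$, and noted that no example with a steady force was known to saturate the Doering--Foias bound \cite{DF02}. In all these works the forces are controlled, uniformly in $\nu$, only in spaces with less than one derivative.

The second prediction concerns the structure functions
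\begin{align*}
S^\nu_\|(t,\ell)&:=\frac1{4\pi}\int_{\mS^2}\int_{\mT^3}(\delta_{\ell\hat n}v_\nu\cdot\hat n)^3\,\dif x\,\dif S(\hat n),\\
S^\nu_0(t,\ell)&:=\frac1{4\pi}\int_{\mS^2}\int_{\mT^3}|\delta_{\ell\hat n}v_\nu|^2\,\delta_{\ell\hat n}v_\nu\cdot\hat n\,\dif x\,\dif S(\hat n),
\end{align*}
where $\delta_hv(x)=v(x+h)-v(x)$. Put $c_\|=4/5$ and $c_0=4/3$, and let $\bullet$ stand for either index. The $4/5$ and $4/3$ laws assert that $S^\nu_\bullet\approx-c_\bullet\eps\ell$ for $\ell$ in an inertial range $[\ell_D,\ell_I]$. Throughout, $\ell_D=\ell_D(\nu)\to0$ as $\nu\to0$. Conditional results for long-time or stationary averages are given in \cite{NT99,BCZPSW19,Du24}.

For the initial value problem, set
\begin{gather*}
\eps_\nu(t):=\frac12\|v_\nu(0)\|_{L^2}^2-\frac12\|v_\nu(t)\|_{L^2}^2+\int_0^t\la f_\nu,v_\nu\ra\dif\tau,\\
R^\nu_\bullet(t,\ell):=\int_0^t\frac{S^\nu_\bullet(\tau,\ell)}{\ell}\dif\tau+c_\bullet\eps_\nu(t).
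\end{gather*}
Hofmanov\'a, Pappalettera, Zhu and Zhu \cite[Theorem 1.1]{HPZZ} proved that, for $1\le p<\infty$,
\begin{equation}\label{eq:law}
\lim_{\ell_I\to0}\limsup_{\nu\to0}\sup_{\ell\in[\ell_D,\ell_I]}\|R^\nu_\bullet(\cdot,\ell)\|_{L^p(0,1)}=0.
\end{equation}
They assume a fixed initial datum and uniform bounds for $f_\nu$ in $L^{1+\sigma}(0,1;L^2)$ and for $v_\nu$ in $L^q(0,1;H^\alpha)$, where $\sigma>0$, $\alpha\in(0,1)$, $q\in[1,2]$. They take $\ell_D=\nu^K$ with $K<1/(2-\alpha q)$. Their result applies to the solutions of \cite{BCCDLS}. Novack \cite[Corollary 1.6]{No23} proved \eqref{eq:law} under a Besov bound, and obtained uniformity in time under a further regularity assumption. For related versions see \cite{DDII25} and \cite[Theorem 4.3]{Dr26}.

We first determine exactly when \eqref{eq:law} holds. Our standing assumption concerns only the data.

\smallskip
(\textbf{A}) The $v_\nu$ are Leray--Hopf solutions to \eqref{eq:v} on $[0,1]\times\mT^3$, the data $v_\nu(0)$ lie in a compact subset of $L^2$, and the functions $t\mapsto\|f_\nu(t)\|_{L^2}$ are uniformly integrable.
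\smallskip

The quantity
$$\omega_\ell(w):=\sum_{k\in\mathbb Z^3}\min(1,\ell^2|k|^2)\,|\hat w(k)|^2$$
is comparable to the second order structure function of $w$. Consider the conditions
\begin{align}
&\lim_{\ell\to0}\limsup_{\nu\to0}\int_0^1\omega_\ell(v_\nu(t))\,\dif t=0,\tag{\textbf{C}}\label{C}\\
&\lim_{\nu\to0}\frac{\nu}{\ell_D^2}\int_0^1(1-t)\,\omega_{\ell_D}(v_\nu(t))\,\dif t=0.\tag{\textbf{D}}\label{D}
\end{align}
Under (\textbf{A}), condition \eqref{C} says that every sequence $v_{\nu_j}$ with $\nu_j\to0$ is precompact in $L^2((0,1)\times\mT^3)$.

\begin{theorem}\label{th:crit}
Assume {\em(\textbf{A})}, and fix $p\in[1,\infty)$ and $\bullet\in\{\|,0\}$.

{\em(i)} If \eqref{C} and \eqref{D} hold, then \eqref{eq:law} holds with $c\ell_D$ in place of $\ell_D$, for every $c>0$.

{\em(ii)} Suppose that the forces lie in a compact subset of $L^1(0,1;L^2)$. If \eqref{eq:law} holds for some $\ell_D$, then \eqref{C} holds. If it holds with $c\ell_D$ for every $c>0$, then \eqref{D} holds as well.

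{\em(iii)} Suppose \eqref{C}, and let $\emptyset\ne\Theta\subset[0,1]$ and $\ell_D=\sqrt\nu$. Then \eqref{eq:law} holds with the supremum over $t\in\Theta$ in place of the $L^p$ norm if and only if
$$\lim_{\ell\to0}\limsup_{\nu\to0}\sup_{t\in\Theta}\omega_\ell(v_\nu(t))=0.$$
\end{theorem}

\begin{remark}
(i) Condition \eqref{C} implies \eqref{D} for $\ell_D=\sqrt\nu$. It even does so for the smaller scale $\ell_D=\sqrt\nu\,(\nu+\int_0^1\omega_{\sqrt\nu}(v_\nu)\dif t)^{1/4}=o(\sqrt\nu)$.

(ii) Under the hypotheses of \cite{HPZZ}, interpolation gives $\int_0^1\omega_\ell(v_\nu)\dif t\lesssim\ell^{\alpha q}$. Hence \eqref{C} holds, and so does \eqref{D} whenever $\ell_D/\nu^{1/(2-\alpha q)}\to\infty$. The $L^p$ law of \cite{No23} follows in the same way.

(iii) Condition \eqref{C} is not automatic. The second subfamily in \cite[Theorem 2.1]{Ch23} has a fixed datum and convergent forces, and it fails to converge strongly on a whole time interval. After rescaling time, it therefore violates \eqref{eq:law} for every choice of $\ell_D$.
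\end{remark}

Like its predecessors, Theorem~\ref{th:crit} is conditional, and it does not provide a positive dissipation rate. Our main result is unconditional. It gives both of Kolmogorov's predictions with smooth steady forces and with no averaging in time.

\begin{theorem}\label{th:main}
There exist $\nu_0,\eps,C>0$ and $f\in C^\infty(\mT^3;\mR^3)$ with the following property. For every $\nu\in(0,\nu_0)$ there are a force $f_\nu$ and a smooth solution $v_\nu$ to \eqref{eq:v} on $[0,\infty)\times\mT^3$, with $v_\nu(0)=0$, such that:

{\em(i)} For every $k\geq0$,
$$\sup_{\nu\in(0,\nu_0)}\Big(\|v_\nu\|_{L^\infty([0,\infty)\times\mT^3)}+\|f_\nu\|_{C^k([0,\infty)\times\mT^3)}\Big)<\infty.$$

{\em(ii)} For $t\geq2\nu^{-1/2}$ the fields $v_\nu=u_\nu$ and $f_\nu=\bar f_\nu$ do not depend on time. As $\nu\to0$,
$$\bar f_\nu\to f\quad\text{in }C^\infty(\mT^3),\qquad\nu\|\nabla u_\nu\|_{L^2}^2\to\eps.$$

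{\em(iii)} For $t\geq2\nu^{-1/2}$, $\ell>0$ and $\bullet\in\{\|,0\}$,
$$\left|\frac{S^\nu_\bullet(t,\ell)}{\ell}+c_\bullet\nu\|\nabla u_\nu\|_{L^2}^2\right|\le C\Big(\ell^2+\frac\nu{\ell^2}\Big),\qquad\left|\frac{S^\nu_\bullet(t,\ell)}{\ell}\right|\le C\frac{\ell^2}{\nu}.$$
In particular, whenever $\ell_D/\sqrt\nu\to\infty$,
$$\lim_{\ell_I\to0}\limsup_{\nu\to0}\sup_{\ell\in[\ell_D,\ell_I]}\ \sup_{t\geq2\nu^{-1/2}}\left|\frac{S^\nu_\|(t,\ell)}{\ell}+\frac45\eps\right|=0,$$
and likewise for the $4/3$ law. Both laws fail at $\ell=c\sqrt\nu$ if $c>0$ is small.
\end{theorem}

By weak--strong uniqueness, $v_\nu$ is the only Leray--Hopf solution with its data. To our knowledge, anomalous dissipation with bounded energy and forces bounded in every $C^k$ was not known before, either for steady states or for long-time averages.

The flow $u_\nu$ is a smooth vortex ring with swirl, carrying a wave of wavelength $\sqrt\nu$ whose amplitude does not vanish with $\nu$. The wave draws energy from the ring and loses it to viscosity. The force acts on the wave only through an error of order $O(\nu^\infty)$.

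The ideas behind this mechanism have a history. The energy transfer is a short-wave instability of the kind studied by Lifschitz and Hameiri \cite{LH91}. Short vortices which hold a mean flow at marginal stability appear in the formal asymptotics of Hall and Lakin \cite{HL88}. Shear-amplified oscillations and corrections to all orders are used to obtain a smooth force in the blow-up construction of OpenAI \cite{OAI26}, see also \cite{LR26}, where the viscosity is fixed and the oscillations are transient pulses. Our wave is steady and solves a nonlinear equation at leading order. This equation is parabolic, with the angle around the core of the ring as its time variable, so it can be solved without loss of derivatives. We use no result from these papers.

One would like the force not to depend on $\nu$ at all. We achieve this in the following weaker sense.

\begin{theorem}\label{th:one}
Let $\mathcal V\subset(0,\nu_0)$ be countable. There is a single smooth force $f_*$ on $[0,\infty)\times\mT^3$, with bounded derivatives of every order, which has the following property. For each $\nu\in\mathcal V$ there are a Leray--Hopf solution with force $f_*$ and zero initial datum, and times $t_n\to\infty$ depending on $\nu$, such that the averages over $[0,t_n]$ of its energy, of its viscous dissipation and of $S^\nu_\bullet(\cdot,\ell)$, $\ell>0$, converge to the corresponding quantities for $u_\nu$.
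\end{theorem}

\begin{remark}\label{rem:open}
We do not prove that Theorem~\ref{th:main} holds with $\bar f_\nu=f$ exactly, and Theorem~\ref{th:one} gives no control along other sequences of times. We make no claim of stability. Moreover, the states $u_\nu$ do not have Kolmogorov's scaling. They transfer energy directly from scale one to scale $\sqrt\nu$, and their absolute structure functions are of order one throughout the inertial range, see Remark~\ref{rem:flat}. So for steady states, in contrast with Theorem~\ref{th:crit}, the $4/5$ law does not imply compactness.
\end{remark}

\section{Criterion for the $4/5$ and $4/3$ law}

We use the following notion of solution.

\begin{definition}
Let $f_\nu\in L^1(0,1;L^2)$. A Leray--Hopf solution is a divergence-free distributional solution $v_\nu\in C_w([0,1];L^2)\cap L^2(0,1;H^1)$ to \eqref{eq:v} such that $\nu\int_0^t\|\nabla v_\nu\|_{L^2}^2\dif\tau\le\eps_\nu(t)$ for all $t$. Solutions on other time intervals are defined in the same way.
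\end{definition}

Under (\textbf{A}), the energy inequality gives
\begin{equation}\label{eq:en}
\sup_\nu\Big(\sup_t\|v_\nu(t)\|_{L^2}^2+\nu\int_0^1\|\nabla v_\nu\|_{L^2}^2\dif t\Big)<\infty.
\end{equation}
By the equation, each Fourier coefficient of $v_\nu$ is then bounded in $W^{1,1}(0,1)$, hence precompact in $L^2(0,1)$. Since \eqref{C} is equivalent to uniform smallness of the Fourier tails as $\nu\to0$, this justifies its description as compactness. We will often use that $\omega_\ell$ is nondecreasing and $\ell^{-2}\omega_\ell$ is nonincreasing in $\ell$.

Define
$$m_0(z):=\frac34\int_{-1}^1(1-u^2)\cos(zu)\dif u,\qquad m_\|(z):=\frac{15}{16}\int_{-1}^1(1-u^2)^2\cos(zu)\dif u.$$
Both are characteristic functions of probability densities. Taylor expansion at $0$ and two integrations by parts give
\begin{equation}\label{eq:m}
1-m_\bullet(z)\asymp\min(1,z^2),\qquad|m_\bullet(z)|\lesssim\min(1,z^{-2}).
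\end{equation}
Let $M=M_{\bullet,\ell}$ be the Fourier multiplier with symbol $m_\bullet(\ell|k|)$. The next statement is a spectral form of the classical K\'arm\'an--Howarth--Monin relation, cf. \cite{Fr95,BCZPSW19}.

\begin{proposition}\label{prop:khm}
The structure functions of any divergence-free $v\in H^1$ satisfy
\begin{equation}\label{eq:kin}
S_\bullet(\ell)=-c_\bullet\ell\,\la v\cdot\nabla v,Mv\ra.
\end{equation}
For a Leray--Hopf solution and all $t,\ell$ we have
\begin{equation}\label{eq:khm}
c_\bullet^{-1}R^\nu_\bullet(t,\ell)=E(0)-E(t)+I(t)+V(t),
\end{equation}
where
\begin{gather*}
E(t)=\frac12\la(1-M)v_\nu,v_\nu\ra(t),\qquad I(t)=\int_0^t\la(1-M)f_\nu,v_\nu\ra\dif\tau,\\
V(t)=\nu\int_0^t\la M\nabla v_\nu,\nabla v_\nu\ra\dif\tau.
\end{gather*}
\end{proposition}

\begin{proof}
By density we may take $v$ smooth in \eqref{eq:kin}. Put $v'=v(\cdot+\ell\hat n)$. The integrand of $S_\bullet$ is $b(v'-v,v'-v,v'-v)$ for a symmetric trilinear form $b$ which is odd in $\hat n$. The two pure cubes cancel after integration in $x$. A translation in $x$ and the change $\hat n\to-\hat n$ show that the two mixed terms contribute equally. Thus $S_\bullet$ is the average over $x$ and $\hat n$ of $6b(v,v,v')$, which equals
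$$6(v\cdot\hat n)^2(v'\cdot\hat n)\quad\text{for }S_\|,\qquad2|v|^2(v'\cdot\hat n)+4(v\cdot\hat n)(v\cdot v')\quad\text{for }S_0.$$
The spherical average of $e^{iy\cdot\hat n}$ is $\Phi(|y|^2/2):=\frac12\int_{-1}^1\cos(|y|u)\dif u$. Integration by parts gives $\Phi'=-m_0(|y|)/3$ and $\Phi''=m_\|(|y|)/15$. Differentiate once and three times in $y$, set $y=\ell k$, and use $k\cdot\hat v(k)=0$. This yields
\begin{align*}
\frac1{4\pi}\int_{\mS^2}\hat n_jv_i'\,\dif S&=\frac\ell3\p_jM_{0,\ell}v_i,\\
\frac1{4\pi}\int_{\mS^2}\hat n_i\hat n_j(v'\cdot\hat n)\dif S&=\frac\ell{15}\big(\p_jM_{\|,\ell}v_i+\p_iM_{\|,\ell}v_j\big).
\end{align*}
In both cases $S_\bullet=c_\bullet\ell\int v_iv_j\p_jMv_i\,\dif x$, which is \eqref{eq:kin}.

Each Fourier coefficient of $v_\nu$ is absolutely continuous in time. Multiply the equation for $\frac12|\hat v_\nu(k)|^2$ by $m_\bullet(\ell|k|)$, integrate in time and sum over $k$. The sums converge absolutely, since $|k|\,|m_\bullet(\ell|k|)|$ is bounded and $v_\nu\otimes v_\nu\in L^1(0,1;L^2)$. With \eqref{eq:kin} we get
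$$\int_0^t\frac{S^\nu_\bullet}{c_\bullet\ell}\dif\tau=\frac12\la Mv_\nu,v_\nu\ra\Big|_0^t-\int_0^t\la Mf_\nu,v_\nu\ra\dif\tau+V(t).$$
Adding $\eps_\nu(t)$ gives \eqref{eq:khm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:crit}]
By \eqref{eq:m},
\begin{equation}\label{eq:EIV}
\begin{gathered}
E(t)\asymp\omega_\ell(v_\nu(t)),\qquad\sup_t|I(t)|\lesssim\int_0^1\omega_\ell(f_\nu)^{1/2}\omega_\ell(v_\nu)^{1/2}\dif\tau,\\
|V(t)|\lesssim\frac\nu{\ell^2}\int_0^t\omega_\ell(v_\nu)\dif\tau\le\nu\int_0^1\|\nabla v_\nu\|_{L^2}^2\dif\tau.
\end{gathered}
\end{equation}
By \eqref{eq:en}, $R^\nu_\bullet$ is uniformly bounded, so it suffices to consider $p=1$. Call a quantity negligible if $\lim_{\ell_I\to0}\limsup_{\nu\to0}\sup_{0<\ell\le\ell_I}$ of it is zero. The term $E(0)$ is negligible because the data are precompact. Under \eqref{C}, so is $\|E\|_{L^1}$. So is $\sup_t|I|$, because for every $L>0$
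$$\sup_t|I|\lesssim L\Big(\int_0^1\omega_\ell(v_\nu)\dif\tau\Big)^{1/2}+\int_{\{\|f_\nu\|_{L^2}>L\}}\|f_\nu\|_{L^2}\dif\tau.$$

(i) For $\ell\geq c\ell_D$ we have
$$\|V\|_{L^1}\lesssim\max(1,c^{-2})\frac\nu{\ell_D^2}\int_0^1(1-t)\,\omega_{\ell_D}(v_\nu(t))\dif t.$$
This tends to zero by \eqref{D}, and the claim follows from \eqref{eq:khm}.

(ii) Since the forces are precompact, $\sup_t|I|$ is now negligible without \eqref{C}. For fixed $\ell$ we have $|V|\lesssim\nu\ell^{-2}\to0$, and $\ell\geq\ell_D$ for small $\nu$. Solving \eqref{eq:khm} for $E(t)$ shows that \eqref{eq:law} implies \eqref{C}.

Next let $\mathfrak m_\nu$ be the measure on $[0,\infty)$ which places, for each $k$, the mass $\nu|k|^2\int_0^1(1-t)|\hat v_\nu(t,k)|^2\dif t$ at the point $\ell_D|k|$. The total masses are bounded by \eqref{eq:en}. If \eqref{eq:law} holds with $c\ell_D$, then \eqref{C} and \eqref{eq:khm} at $\ell=c\ell_D$ give
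$$\int m_\bullet(cz)\,\mathfrak m_\nu(\dif z)=\int_0^1V(t)\dif t\to0.$$
As $m_\bullet$ vanishes at infinity, any vague limit point $\mathfrak m$ satisfies $\int m_\bullet(cz)\mathfrak m(\dif z)=0$ for all $c>0$. Letting $c\to0$ gives $\mathfrak m=0$. Hence $\int\min(1,z^{-2})\mathfrak m_\nu(\dif z)\to0$, which is \eqref{D}.

(iii) For $\ell\geq\sqrt\nu$ we have $\sup_t|V|\lesssim\int_0^1\omega_{\sqrt\nu}(v_\nu)\dif t\to0$. Thus $R^\nu_\bullet(t,\ell)=-c_\bullet E(t)$ up to an error which is negligible uniformly in $t$. We conclude by the first relation in \eqref{eq:EIV}.
\end{proof}

\section{Steady solutions with smooth forcing}

In this section $\mu:=\sqrt\nu$. We construct a velocity and a pressure, and define the force to be their residual in \eqref{eq:v}. The task is to make the oscillating part of this residual vanish to all orders in $\mu$.

\subsection{The ansatz}

Inside the cube $(-\pi,\pi)^3$ we use toroidal coordinates
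$$x=(r\cos\theta,r\sin\theta,\rho\sin s),\qquad r=2+\rho\cos s,\qquad0<\rho<1.$$
The Jacobian is $J=\rho r$, and $e_\rho,e_s,e_\theta$ is the associated orthonormal frame. All our fields will be supported in $\frac14<\rho<\frac34$ and extended by zero. Write $v=v_\rho e_\rho+v_se_s+v_\theta e_\theta$ and $\mathcal T=v_\rho\p_\rho+\rho^{-1}v_s\p_s+r^{-1}v_\theta\p_\theta$. Then
\begin{equation}\label{eq:coord}
\begin{aligned}
J\dv v&=\p_\rho(Jv_\rho)+\p_s(rv_s)+\p_\theta(\rho v_\theta),\\
(v\cdot\nabla v)_\rho&=\mathcal Tv_\rho-v_s^2/\rho-v_\theta^2\cos s/r,\\
(v\cdot\nabla v)_s&=\mathcal Tv_s+v_\rho v_s/\rho+v_\theta^2\sin s/r,\\
(v\cdot\nabla v)_\theta&=r^{-1}\mathcal T(rv_\theta).
\end{aligned}
\end{equation}
Each component of $\Delta v$ is $\p_\rho^2$ of the corresponding component of $v$, plus terms containing at most one $\rho$-derivative. The coefficients of these terms are smooth functions of $(\rho,s)$.

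A \emph{profile} is a smooth function of $(T,\rho,s,Z)$ which is $2\pi$-periodic in $s$ and $Z$. It defines a function of $(t,x)$ through
\begin{equation}\label{eq:sub}
T=\mu t,\qquad Z=\rho/\mu+\theta.
\end{equation}
Under this substitution $\p_t$, $\p_\rho$ and $\p_\theta$ become $\mu\p_T$, $\mu^{-1}D$ and $\p_Z$, where $D:=\p_Z+\mu\p_\rho$. Let $\Pi$ be the operator which subtracts the $Z$-average, and let $\p_Z^{-1}$ be the primitive with zero $Z$-average.

The unknowns are two functions $\lambda,\beta$ of $(T,\rho)$, and profiles $W=(B,\Gamma)$ and $P$ with zero $Z$-average. Given an amplitude $a=a(T,\rho)$ and a constant $\kappa>0$, both chosen below, put
$$g=\kappa\sin s+\beta,\qquad\phi=\p_Z^{-1}(r^2B),\qquad\chi=\p_Z^{-1}(\rho\Gamma/r),$$
and
\begin{equation}\label{eq:ans}
\begin{gathered}
v_\rho=-\frac{\mu a}J(\p_s\phi+\p_Z\chi),\qquad v_s=\frac{\lambda+D(a\phi)}r,\\
v_\theta=\frac{\lambda g}r+\frac{D(a\chi)}\rho,\qquad p=\mu aP.
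\end{gathered}
\end{equation}
By \eqref{eq:coord}, $\dv v=0$ exactly. Let $N$ be the profile of
$$\p_tv+v\cdot\nabla v+\nabla p-\mu^2\Delta v.$$
Because $v_\rho$ and $p$ carry a factor $\mu$, the residual $N$ is a polynomial in $\mu$, with no negative powers. At $\mu=0$ we have $v_\rho=0$, $v_s=\lambda/r+arB$, $rv_\theta=\lambda g+a\Gamma$ and
$$J\mathcal T=(\lambda+ar^2B)\p_s+\Big(\frac{\lambda\rho g}r-a\p_s\phi\Big)\p_Z=:\mathcal T_0.$$
Therefore, at $\mu=0$,
\begin{align*}
\rho N_s&=r^{-1}\big(\mathcal T_0v_s+\rho\sin s\,v_\theta^2\big)-\rho\,\p_Z^2v_s,\\
JrN_\theta&=\mathcal T_0(rv_\theta)-J\p_Z^2(rv_\theta),\\
N_\rho&=a\p_ZP-v_s^2/\rho-v_\theta^2\cos s/r.
\end{align*}
We expand, using the identity $\p_s(rB)+r^2B\,\p_s(1/r)=r\p_sB$, and obtain
\begin{equation}\label{eq:lead}
\Pi(\rho N_s,JrN_\theta)\big|_{\mu=0}=a\big(LW+a\,\mathcal Q(W)\big).
\end{equation}
Here
$$L=\lambda\Big(\p_s+\frac{\rho g}r\p_Z+A\Big)-J\p_Z^2,\qquad A=\begin{pmatrix}0&2\rho r^{-3}g\sin s\\\kappa r^2\cos s&0\end{pmatrix},$$
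and
$$\mathcal Q(W)=\Pi\Big(rB\,\p_s(rB)-\p_s\phi\,\p_ZB+\rho r^{-3}\sin s\,\Gamma^2,\ \ r^2B\,\p_s\Gamma-\p_s\phi\,\p_Z\Gamma\Big).$$
No derivative in $T$ or $\rho$ occurs in \eqref{eq:lead}, so at this order $\rho$ and $a$ are parameters.

\subsection{The wave profile}

Let $\cX_0$ be the space of $W\in H^2(\mT^2_{s,Z};\mR^2)$ with zero $Z$-average, and let
$$\cX_1=\{W\in\cX_0:\p_sW,\ \p_Z^2W\in\cX_0\}$$
with its graph norm. Since $H^2(\mT^2)$ is an algebra, $\mathcal Q$ is a bounded quadratic map $\cX_1\to\cX_0$. Both $L$ and $\mathcal Q$ depend smoothly on their parameters.

We solve $LW+a\mathcal Q(W)=0$ by a bifurcation argument in the manner of \cite{CR71}. The parameter $\lambda$ adjusts the growth rate of the wave, and $\beta$ adjusts its drift in $Z$. The second adjustment is possible because of the term $\theta$ in \eqref{eq:sub}.

\begin{lemma}\label{lem:lin}
There are $\kappa,\lambda_*>0$ such that the operator $L_*:\cX_1\to\cX_0$ corresponding to $(\rho,\lambda,\beta)=(\frac12,\lambda_*,0)$ has a two-dimensional kernel, spanned by smooth functions $w_*$ and $\p_Zw_*$. Moreover, with $\pr W:=\int_{\mT^2}(W\cdot w_*,W\cdot\p_Zw_*)$, the map
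\begin{equation}\label{eq:iso}
(\dot W,\dot\lambda,\dot\beta)\mapsto\big(L_*\dot W+(\dot\lambda\,\p_\lambda L+\dot\beta\,\p_\beta L)w_*,\ \pr\dot W\big)
\end{equation}
is an isomorphism $\cX_1\times\mR^2\to\cX_0\times\mR^2$.
\end{lemma}

\begin{proof}
Fix $\rho=\frac12$. For $\beta=0$, the monodromy matrix of $Y'+AY=0$ over $s\in[0,2\pi]$ is
$$\mathrm{Id}-\kappa\begin{pmatrix}0&\int_0^{2\pi}r^{-3}\sin^2s\,\dif s\\2\pi&0\end{pmatrix}+O(\kappa^2).$$
Its determinant is one, because $A$ is trace free. The off-diagonal entries of the displayed matrix are positive, so this matrix has distinct real eigenvalues. Hence we can fix $\kappa>0$ small so that, for $\beta$ near $0$, the monodromy matrix has eigenvalues $e^{\pm\sigma(\beta)}$ with $\sigma$ smooth and positive.

We have $L(Y(s)e^{inZ})=e^{inZ}L_nY$, where
$$L_n=\lambda\Big(\p_s+A+\frac{in\rho g}r+\frac{n^2J}\lambda\Big).$$
The last two terms are scalar. Moreover, $\int_0^{2\pi}J\dif s=2\pi$ and $\int_0^{2\pi}r^{-1}\sin s\,\dif s=0$. So the Floquet multipliers of $L_nY=0$ are
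$$\exp\Big(\pm\sigma(\beta)-\frac{2\pi n^2}\lambda-in\gamma\beta\Big),\qquad\gamma:=\frac12\int_0^{2\pi}\frac{\dif s}r>0.$$
Put $\lambda_*=2\pi/\sigma(0)$. At $(\lambda_*,0)$, and for $n\neq0$, a multiplier equals one only when $n=\pm1$ and the sign is $+$. Let $Y_*$ be a nonzero periodic solution for $n=1$. Then the kernel of $L_*$ is as stated, with $w_*=\operatorname{Re}(Y_*e^{iZ})$.

The change of variable $\dif\tilde s=J\dif s$ turns $\lambda_*\p_s-J\p_Z^2$ into $J(\lambda_*\p_{\tilde s}-\p_Z^2)$. By Fourier series this is an isomorphism $\cX_1\to\cX_0$. The other terms of $L_*$ are compact, because $|n|/(|j|+n^2)\to0$ as $|j|+|n|\to\infty$ with $n\ne0$. Thus $L_*$ and the map \eqref{eq:iso} are Fredholm of index zero. It remains to prove injectivity.

Let $\Lambda=\frac1{2\pi}(\sigma(\beta)-2\pi/\lambda-i\gamma\beta)$, which vanishes at $(\lambda_*,0)$. The corresponding Floquet solution of $L_1$ is $e^{\Lambda s}Y$, where $Y$ is periodic, depends smoothly on $(\lambda,\beta)$ and equals $Y_*$ at $(\lambda_*,0)$. It satisfies $L_1Y=-\lambda\Lambda Y$. Differentiating at $(\lambda_*,0)$ in the direction $(\dot\lambda,\dot\beta)$ gives
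$$\dot L_1Y_*+L_1\dot Y=-\lambda_*\dot\Lambda Y_*.$$
Suppose that $(\dot W,\dot\lambda,\dot\beta)$ is in the kernel of \eqref{eq:iso}. Taking the coefficient of $e^{iZ}$, we find a periodic $y$ with $L_1y=\lambda_*\dot\Lambda Y_*$. Then $y-\dot\Lambda sY_*$ solves the homogeneous equation. Hence $\dot\Lambda Y_*(0)$ lies in the range of $\mathcal M-\mathrm{Id}$, where $\mathcal M$ is the monodromy matrix of $L_1$. This range is the eigenline of $\mathcal M$ for the eigenvalue $e^{-2\sigma(0)}$, while $Y_*(0)$ is an eigenvector for the eigenvalue $1$. So $\dot\Lambda=0$. Its imaginary part gives $\dot\beta=0$, and then its real part gives $\dot\lambda=0$. Finally, $L_*\dot W=0$ and $\pr\dot W=0$ imply $\dot W=0$.
\end{proof}

Write $U=(W,\lambda,\beta)$ and $\mathcal F(U;\rho,a)=LW+a\mathcal Q(W)$.

\begin{proposition}\label{prop:prof}
There are $\eta\in(0,\frac18)$ and a family $U^0(\rho,a)=(W^0,\lambda^0,\beta^0)$, defined for $|\rho-\frac12|\le2\eta$ and $|a|\le\eta$ and jointly smooth in $(\rho,a,s,Z)$, such that
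$$\mathcal F(U^0;\rho,a)=0,\qquad\pr W^0=\pr w_*\neq0.$$
For every smooth $h\in\cX_0$, the problem $\p_U\mathcal F(U^0;\rho,a)\dot U=h$, $\pr\dot W=0$ has a unique solution $\dot U=\mathcal S_{\rho,a}h$. For all $i,j,k$, uniformly in $(\rho,a)$,
\begin{equation}\label{eq:S}
\|\p_\rho^i\p_a^j\mathcal S_{\rho,a}h\|_{C^k}\le C_{ijk}\|h\|_{C^{k+2}}.
\end{equation}
\end{proposition}

\begin{proof}
To obtain smoothness we add a translation parameter, as in \cite{An90}. For $y\in\mR^2$, let $\mathcal F^y$ and $\pr^y$ be obtained by translating by $y$, in the variables $(s,Z)$, all coefficients of $\mathcal F$ and the two weights in $\pr$. The map
$$(U,\rho,a,y)\mapsto\big(\mathcal F^y(U;\rho,a),\ \pr^yW-\pr w_*\big)\in\cX_0\times\mR^2$$
is smooth. It vanishes at $U=(w_*,\lambda_*,0)$, $\rho=\frac12$, $a=0$, $y=0$, and its $U$-derivative there is \eqref{eq:iso}. The implicit function theorem gives a locally unique zero $U^y(\rho,a)\in\cX_1\times\mR^2$, smooth in $(\rho,a,y)$. It also shows that the inverse of the $U$-derivative at this zero is smooth in $(\rho,a,y)$ in operator norm. Let $\mathcal S^y_{\rho,a}$ be the restriction of this inverse to $\cX_0\times\{0\}$.

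Translations are isometries of $\cX_1$ and are strongly continuous. So for small $y$ and $\eta$, uniqueness gives
$$W^y=W^0(\cdot+y),\qquad(\lambda^y,\beta^y)=(\lambda^0,\beta^0),\qquad(\mathcal S^0_{\rho,a}h)(\cdot+y)=\mathcal S^y_{\rho,a}\big(h(\cdot+y)\big).$$
Since $\cX_1\subset C^0$, the first identity shows that $W^0$ is jointly smooth. Differentiating the last identity in $\rho$ and $a$, and up to $k$ times in $y$ at $y=0$, gives \eqref{eq:S} with $\mathcal S=\mathcal S^0$.
\end{proof}

\subsection{Corrections to all orders}

Choose a smooth $\vartheta:\mR\to[0,1]$ which vanishes exactly for $T\le1$ and equals one for $T\geq2$. Put
$$d(T,\rho)=\vartheta(T)\Big(1-\frac{(\rho-\frac12)^2}{\eta^2}\Big),\qquad a=\begin{cases}\eta e^{-1/d},&d>0,\\0,&d\le0.\end{cases}$$
Then $a$ is smooth with bounded derivatives. The leading term
$$U_0=(W_0,\lambda_0,\beta_0):=U^0(\rho,a(T,\rho))$$
is smooth with bounded derivatives on $\{T\geq0,\ |\rho-\frac12|\le2\eta\}$.

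The corrections may be singular where $d$ vanishes. Let $\cA$ be the class of profiles on $\{d>0\}$ which are independent of $T$ for $T\geq2$, and each of whose derivatives is bounded by a constant times a negative power of $d$. It is an algebra, stable under differentiation and under $\Pi$ and $\p_Z^{-1}$. By \eqref{eq:S}, $\mathcal S_{\rho,a(T,\rho)}$ maps elements of $\cA$ with zero $Z$-average into $\cA$. Every derivative of $a$ belongs to $a\cA$, and every element of $a\cA$ has bounded derivatives of all orders.

The terms of $N$ which contain none of $aW$, $aP$ or their derivatives are independent of $Z$. Consequently, on $\{d>0\}$,
$$\Pi(\rho N_s,JrN_\theta,N_\rho)=a\,\mathcal N(U,P,\mu).$$
Here $\mathcal N$ is a polynomial in $\mu$. Its coefficients are built from $U$, $P$ and fixed elements of $\cA$ by sums, products, derivatives, $\Pi$ and $\p_Z^{-1}$. By \eqref{eq:lead},
$$\mathcal N(U,P,0)=\big(\mathcal F(U;\rho,a),\ \p_ZP-\mathcal K(U)\big),$$
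where
$$\mathcal K(U)=\Pi\Big[\frac{2\lambda B+ar^2B^2}\rho+\frac{\cos s}{r^3}\big(2\lambda g\Gamma+a\Gamma^2\big)\Big].$$
Set $P_0=\p_Z^{-1}\mathcal K(U_0)$, which also has bounded derivatives. Then $\mathcal N(U_0,P_0,0)=0$.

\begin{lemma}\label{lem:form}
There are $U_j=(W_j,\lambda_j,\beta_j)$ and $P_j$ in $\cA$, $j\geq1$, such that for every $n$
$$\mathcal N\Big(\sum_{j=0}^n\mu^jU_j,\ \sum_{j=0}^n\mu^jP_j,\ \mu\Big)$$
is $\mu^{n+1}$ times a polynomial in $\mu$ with coefficients in $\cA$. The functions $\lambda_j,\beta_j$ depend only on $(T,\rho)$, and $W_j,P_j$ have zero $Z$-average.
\end{lemma}

\begin{proof}
The coefficient of $\mu^j$ has the form
$$\big(\p_U\mathcal F(U_0;\rho,a)U_j-h_j,\ \ \p_ZP_j-\p_U\mathcal K(U_0)U_j-h_j'\big),$$
where $h_j,h_j'$ are determined by the $U_i,P_i$ with $i<j$. They have zero $Z$-average, and by induction they belong to $\cA$. Take $U_j=\mathcal S_{\rho,a}h_j$ and $P_j=\p_Z^{-1}(\p_U\mathcal K(U_0)U_j+h_j')$.
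\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Step 1: cut-off.} Let $\zeta_0$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\mu$ put $\zeta=\zeta_0(d\log^2\mu)$. For fixed $n\geq2$ set
$$(U,P)=(U_0,P_0)+\zeta\sum_{j=1}^n\mu^j(U_j,P_j).$$
On the support of $\zeta$ we have $1/d\le\log^2\mu$. So $(U,P)$ is smooth across $\{d=0\}$, and in every $C^k$ norm of profiles
\begin{equation}\label{eq:close}
(U,P)-(U_0,P_0)=O(\mu|\log\mu|^{K})
\end{equation}
for some $K=K(n,k)$.

Let $\xi(T,\rho)$ be smooth, equal to one on $\{T\geq1,\ |\rho-\frac12|\le\eta\}$, equal to zero if $T\le\frac12$ or $|\rho-\frac12|\geq\frac32\eta$, and independent of $T$ for $T\geq1$. Define $v_\nu$ and $p_\nu$ by \eqref{eq:ans} and \eqref{eq:sub}, with $\xi\lambda$ in place of $\lambda$. This replacement changes nothing on $\{d>0\}$. Let $f_\nu$ be the field with profile $N$. Then \eqref{eq:v} holds exactly. Both $v_\nu$ and $f_\nu$ vanish near $t=0$, and they are independent of time for $t\geq2/\mu$.

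\emph{Step 2: the force.} We claim that $\Pi N=O(\mu^{n+1})$ in every $C^k$ norm of profiles. There are three regions.
\begin{itemize}
\item Where $d>2/\log^2\mu$ we have $\zeta=1$. The claim follows from Lemma~\ref{lem:form}, since elements of $a\cA$ have bounded derivatives.
\item Where $0<d\le2/\log^2\mu$, we use that the derivatives of $(U,P)$ are bounded uniformly in $\mu$, by \eqref{eq:close}. So each derivative of $a\mathcal N$ is bounded, for some $K'$, by
$$Ce^{-1/d}d^{-K'}\le C'e^{-1/(2d)}\le C'e^{-\frac14\log^2\mu}=O(\mu^{n+1}).$$
\item Where $d\le0$ the amplitude $a$ vanishes to infinite order, and hence so does $\Pi N$.
\end{itemize}
After the substitution \eqref{eq:sub}, each derivative in $(t,x)$ costs at most a factor $\mu^{-1}$. Thus $\Pi N$ contributes $O(\mu)$ to $f_\nu$ in $C^n([0,\infty)\times\mT^3)$.

The average $N-\Pi N$ does not depend on $Z$, so no such factor arises for it. Let $F(T,\rho,s)$ be the $Z$-average of $N$ evaluated at $\mu=0$ on the leading profiles $W_0,\xi\lambda_0,\beta_0,P_0$. We regard $F$ as a vector field $F(T,x)$. It is smooth, independent of $\mu$ and $n$, and independent of $T$ for $T\geq2$. By \eqref{eq:close}, $N-\Pi N-F=O(\mu|\log\mu|^K)$ in every $C^k$, with a new $K$. Similarly, the profile $\mathbf v$ of $v_\nu$ differs by $O(\mu|\log\mu|^K)$ from
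$$\mathbf v_0=\Big(\frac{\xi\lambda_0}r+arB_0\Big)e_s+\frac{\xi\lambda_0(\kappa\sin s+\beta_0)+a\Gamma_0}r\,e_\theta.$$
Hence there are $\mu_n$, which we take strictly decreasing to zero, such that for $\mu\le\mu_n$
\begin{equation}\label{eq:fin}
\|f_\nu-F(\mu t,x)\|_{C^n([0,\infty)\times\mT^3)}+\|\mathbf v-\mathbf v_0\|_{C^n}\le\mu^{1/2}.
\end{equation}
We now use the truncation order $n$ for $\mu\in(\mu_{n+1},\mu_n]$, and set $\nu_0=\mu_2^2$ and $f=F(2,\cdot)$. Then \eqref{eq:fin} gives $\bar f_\nu\to f$ in $C^\infty$. It also gives (i), because for each $k$ the remaining range $\mu\in(\mu_k,\mu_2]$ involves only finitely many $n$ and stays away from zero. Finally, it gives
\begin{equation}\label{eq:der}
\|\nabla^ku_\nu\|_{L^\infty}\lesssim\nu^{-k/2},\qquad k=0,1,2.
\end{equation}

\emph{Step 3: dissipation.} For $T\geq2$, \eqref{eq:fin} shows that $\mu\nabla u_\nu=e_\rho\otimes\p_Z\mathbf v_0+O(\mu^{1/2})$ uniformly, where $\p_Z$ acts on the components. At fixed $(\rho,s)$, integration in $\theta$ is the same as integration in $Z$. Therefore
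$$\nu\|\nabla u_\nu\|_{L^2}^2\to\eps:=\frac1{(2\pi)^3}\int a^2\Big(r^2|\p_ZB_0|^2+r^{-2}|\p_Z\Gamma_0|^2\Big)\Big|_{T=2}J\,\dif\rho\,\dif s\,\dif Z.$$
For each $\rho$, the profile $W_0$ has zero $Z$-average, and it is not zero because $\pr W_0\neq0$. So $\eps>0$, which completes (ii).

\emph{Step 4: the laws.} Testing the steady equation with $u_\nu$ gives $\la\bar f_\nu,u_\nu\ra=\nu\|\nabla u_\nu\|_{L^2}^2$. Testing it with $Mu_\nu$ and using \eqref{eq:kin}, we find
\begin{align*}
\frac{S^\nu_\bullet}{c_\bullet\ell}&=-\nu\|\nabla u_\nu\|_{L^2}^2+\la(1-M)\bar f_\nu,u_\nu\ra+\nu\la M\nabla u_\nu,\nabla u_\nu\ra\\
&=\la(1-M)\bar f_\nu,u_\nu\ra-\nu\la(1-M)\nabla u_\nu,\nabla u_\nu\ra.
\end{align*}
By \eqref{eq:m} and \eqref{eq:der},
\begin{align*}
|\la(1-M)\bar f_\nu,u_\nu\ra|&\lesssim\ell^2\|\Delta\bar f_\nu\|_{L^2}\|u_\nu\|_{L^2}\lesssim\ell^2,\\
\nu|\la M\nabla u_\nu,\nabla u_\nu\ra|&\lesssim\nu\ell^{-2}\|u_\nu\|_{L^2}^2\lesssim\nu/\ell^2,\\
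\nu\la(1-M)\nabla u_\nu,\nabla u_\nu\ra&\lesssim\nu\ell^2\|\Delta u_\nu\|_{L^2}^2\lesssim\ell^2/\nu.
\end{align*}
This proves the two estimates in (iii). The remaining assertions follow from them and (ii).
\end{proof}

\begin{remark}\label{rem:flat}
By the Cauchy--Schwarz inequality in Fourier space and \eqref{eq:der},
$$\nu\|\nabla u_\nu\|_{L^2}^2\le\omega_{\sqrt\nu}(u_\nu)^{1/2}\big(\nu\|\nabla u_\nu\|_{L^2}^2+\nu^2\|\Delta u_\nu\|_{L^2}^2\big)^{1/2}\lesssim\omega_{\sqrt\nu}(u_\nu)^{1/2}.$$
So $\omega_\ell(u_\nu)\gtrsim1$ for $\ell\geq\sqrt\nu$ and small $\nu$. Since $u_\nu$ is uniformly bounded, its absolute structure function of any fixed order is comparable to one on this range. In particular the third order exponent is $0$, whereas it is close to $1$ for the solutions treated in \cite{HPZZ}.
\end{remark}

We conclude with the case of a single force. We use two classical facts \cite{Te95}. Leray--Hopf solutions on $\mT^3$ exist globally for $L^2$ data and smooth forces. With zero force and mean-zero data, they can be chosen to be smooth for large times, with all derivatives tending to zero.

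\begin{proof}[Proof of Theorem~\ref{th:one}]
The fields $v_\nu$ are divergence free and compactly supported in the cube. Hence they have zero mean, and so do the $f_\nu$. Choose a sequence in $\mathcal V$ in which every element appears infinitely often, and a smooth $\psi$ with $\psi=1$ on $(-\infty,\frac13]$ and $\psi=0$ on $[\frac23,\infty)$. We define $f_*$, with zero spatial mean, and the solutions $w_\nu$, $\nu\in\mathcal V$, on consecutive time intervals. The force will vanish near the ends of each interval.

Let $\nu$ be the $n$th term of the sequence. On the $n$th interval, first continue $w_\nu$ with zero force until a late time $t'$, after which it is smooth. Then replace it by $\psi w_\nu$, where $\psi=\psi(t-t')$. This brings it to rest and requires the mean-zero force
$$\psi'w_\nu+(\psi^2-\psi)\dv(w_\nu\otimes w_\nu).$$
We take $t'$ so large that the $C^n$ norm of this force is at most one. From time $t'+1$ on we apply $f_\nu(t-t'-1)$, so that $w_\nu=u_\nu$ after the time $t''=t'+1+2\nu^{-1/2}$. We keep this force until
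$$t_n=n\int_0^{t''}\big(1+\|w_\nu\|_{H^1}^2+\|w_\nu\|_{L^3}^3\big)\dif t<\infty,$$
and then switch it off by the factor $\psi(t-t_n)$. The interval ends at $t_n+1$. On its last unit of time for $w_\nu$, and on the whole interval for the other viscosities, we continue by any Leray--Hopf solution. Concatenation preserves the energy inequality from time zero.

By Theorem~\ref{th:main}(i) and the choice of $t'$, every derivative of $f_*$ is bounded. The interval $[0,t'']$ contributes $O(1/n)$ to each of the averages over $[0,t_n]$, and $w_\nu=u_\nu$ on $[t'',t_n]$. Letting $n\to\infty$ along the indices assigned to $\nu$ finishes the proof.
\end{proof}

\begin{thebibliography}{BCZPSW19}

\bibitem[An90]{An90} S. Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem[BCZPSW19]{BCZPSW19} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith, F. Weber. A sufficient condition for the Kolmogorov 4/5 law for stationary martingale solutions to the 3D Navier--Stokes equations. \emph{Comm. Math. Phys.} 367 (2019).

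\bibitem[BCCDLS24]{BCCDLS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis, M. Sorella. Onsager critical solutions of the forced Navier--Stokes equations. \emph{Commun. Pure Appl. Anal.} 23 (2024).

\bibitem[BDL23]{BDL23} E. Bru\`e, C. De Lellis. Anomalous dissipation for the forced 3D Navier--Stokes equations. \emph{Comm. Math. Phys.} 400 (2023).

\bibitem[Ch23]{Ch23} A. Cheskidov. Dissipation anomaly and anomalous dissipation in incompressible fluid flows. arXiv:2311.04182.

\bibitem[CP25]{CP25} A. Cheskidov, Q. Peng. Anomalous dissipation at Onsager-critical regularity. arXiv:2512.24568.

\bibitem[CR71]{CR71} M. G. Crandall, P. H. Rabinowitz. Bifurcation from simple eigenvalues. \emph{J. Funct. Anal.} 8 (1971).

\bibitem[DDII25]{DDII25} L. De Rosa, T. D. Drivas, M. Inversi, P. Isett. Intermittency and dissipation regularity in turbulence. arXiv:2502.10032.

\bibitem[DF02]{DF02} C. R. Doering, C. Foias. Energy dissipation in body-forced turbulence. \emph{J. Fluid Mech.} 467 (2002).

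\bibitem[Dr26]{Dr26} T. D. Drivas. Mathematical theorems on turbulence. arXiv:2601.09619.

\bibitem[Du24]{Du24} E. Dudley. Necessary and sufficient conditions for Kolmogorov's flux laws on $\mT^2$ and $\mT^3$. \emph{Nonlinearity} 37 (2024).

\bibitem[Fr95]{Fr95} U. Frisch. \emph{Turbulence: The Legacy of A. N. Kolmogorov}. Cambridge University Press, 1995.

\bibitem[HL88]{HL88} P. Hall, W. D. Lakin. The fully nonlinear development of G\"ortler vortices in growing boundary layers. \emph{Proc. Roy. Soc. London A} 415 (1988).

\bibitem[HPZZ23]{HPZZ} M. Hofmanov\'a, U. Pappalettera, R. Zhu, X. Zhu. Kolmogorov $4/5$ law for the forced 3D Navier--Stokes equations. arXiv:2304.14470.

\bibitem[JS24]{JS24} C. J. P. Johansson, M. Sorella. Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field. arXiv:2409.03599.

\bibitem[Kol41]{Kol41} A. N. Kolmogorov. Dissipation of energy in the locally isotropic turbulence. \emph{Dokl. Akad. Nauk SSSR} 32 (1941).

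\bibitem[LR26]{LR26} Z. Lei, X. Ren. A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing. arXiv:2611.41379.

\bibitem[Li26]{Li26} C. Li. An annular spiral construction for anomalous dissipation in the forced Navier--Stokes equations. arXiv:2611.29458.

\bibitem[LH91]{LH91} A. Lifschitz, E. Hameiri. Local stability conditions in fluid dynamics. \emph{Phys. Fluids A} 3 (1991).

\bibitem[NT99]{NT99} Q. Nie, S. Tanveer. A note on third-order structure functions in turbulence. \emph{Proc. Roy. Soc. London A} 455 (1999).

\bibitem[No23]{No23} M. Novack. Scaling laws and exact results in turbulence. arXiv:2310.01375.

\bibitem[OAI26]{OAI26} OpenAI. Finite time blowup for Navier--Stokes. Preprint, September 2026.

\bibitem[Te95]{Te95} R. Temam. \emph{Navier--Stokes Equations and Nonlinear Functional Analysis}. Second edition, SIAM, 1995.

\end{thebibliography}
\end{document}
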